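\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem*{thmA}{Theorem A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bm}{\mathbf m}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Square functions for convex domains]{The Bochner--Riesz square function for convex domains in all dimensions}
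\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B15, 42B25}

\begin{abstract}
Let $\rho$ be a distance function on $\R^d$, homogeneous under a nonisotropic dilation group, whose unit ball is any convex domain transversal to the orbits. We show that the square function associated with $(1-\rho)_+^\lambda$ is bounded on $L^{2d/(d-1)}$ for every $\lambda>-1/2$. This is sharp, and it extends a planar theorem of Cladek to all dimensions. Transversality may be weakened to H\"older continuity of $\rho$. For $d\le3$ we obtain the sharp order for all $1<p<\infty$. The main step is a Littlewood--Paley inequality for arbitrary nested convex sets.
\end{abstract}
\maketitle

\section{Introduction}

Stein's square function \cite{St} controls both the maximal Bochner--Riesz operator and the radial multipliers of H\"ormander type. In the plane, its critical $L^4$ bound is due to Carbery \cite{Ca}, and the resulting multiplier theorem to Carbery, Gasper and Trebels \cite{CGT}. Building on work of Seeger and Ziesler \cite{SZ}, Cladek \cite{Cl} replaced the disc by a rough convex domain and the Euclidean dilations by nonisotropic ones. We describe her setting in $\R^d$, $d\ge2$.

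Let $A$ be a real $d\times d$ matrix whose eigenvalues have positive real parts, and put $t^A=\exp(A\log t)$. Let $\Omega$ be a bounded open convex set containing $0$. The pair $(\Omega,A)$ is \emph{compatible} if
\begin{enumerate}[(C1)]
\item each orbit $\{t^A\xi:t>0\}$, $\xi\ne0$, meets $\partial\Omega$ exactly once;
\item $|n\cdot A\xi|$ is bounded away from zero, as $\xi$ runs over $\partial\Omega$ and $n$ over the unit normals of the supporting hyperplanes at $\xi$.
\end{enumerate}
Under (C1), define $\rho$ by $\rho(\xi)^{-A}\xi\in\partial\Omega$ and $\rho(0)=0$. Then $\{\rho<s\}=s^A\Omega$. The square function is
\[
G^\lambda f(x)=\bigg(\int_0^\infty\Big|\frac{\rho(D)}t\Big(1-\frac{\rho(D)}t\Big)_+^\lambda f(x)\Big|^2\frac{dt}t\bigg)^{1/2}.
\]
The customary factor $\rho(D)/t$ is not displayed in \cite{Cl}, but a factor vanishing at the origin is needed for the integral to converge.

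\begin{thmA}[\cite{Cl}]
If $d=2$, $(\Omega,A)$ is compatible and $\lambda>-1/2$, then $G^\lambda$ is bounded on $L^4(\R^2)$.
\end{thmA}

In $\R^d$ the critical exponent is $p_d=2d/(d-1)$. For the Euclidean ball, boundedness on $L^p$ requires
\[
\lambda>\lambda(p):=\max\Big\{d\Big(\frac1p-\frac12\Big)-\frac12,\ -\frac12,\ d\Big(\frac12-\frac1p\Big)-1\Big\};
\]
see the survey \cite{LRS2}. Sufficiency for large $p$ was shown in \cite{Ch,Se1,LRS1}, among other works. For the ball, the full range now follows from the local smoothing estimates in the 2026 manuscripts of OpenAI, \cite{O1} for $d=3$ and \cite{O2} for all $d$. From the latter, Temur \cite{Te} deduced reverse square function estimates for the light cone and for elliptic quadrics. These recent results concern quadrics, and the proof of Theorem A depends on the exponent $4$. We know of no earlier critical estimate for $G^\lambda$ on general convex domains when $d\ge3$.

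Our main result gives this estimate in every dimension.

\begin{theorem}\label{main}
Let $d\ge2$. Suppose that $(\Omega,A)$ is compatible, or more generally that (C1) holds and $\rho$ is locally H\"older continuous on $\R^d\setminus\{0\}$. Then for $\lambda>-1/2$ and $2\le p\le 2d/(d-1)$,
\[
\|G^\lambda f\|_{L^p(\R^d)}\lesssim\|f\|_{L^p(\R^d)},\qquad f\in\mathcal S(\R^d).
\]
\end{theorem}

The weaker hypothesis adds examples even in the plane. For the disc and $A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, condition (C2) fails and $\rho$ is H\"older of order $1/3$. For compatible pairs we also treat other exponents.

\begin{theorem}\label{range}
Let $(\Omega,A)$ be compatible. Suppose that $d\in\{2,3\}$ and $1<p<\infty$, or that $d\ge4$ and
\begin{equation}\label{prange}
\frac{2(d-1)}{d+1}<p<\frac{2d(d-2)}{(d-1)(d-3)}.
\end{equation}
Then $G^\lambda$ is bounded on $L^p(\R^d)$ for all $\lambda>\lambda(p)$.
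\end{theorem}

Thus for $d\le3$ and $1<p<\infty$, the estimate holds for all compatible pairs exactly when $\lambda>\lambda(p)$. For $d\ge4$ some restriction on $p$ is necessary: there is a compatible pair for which no $\lambda$ works if $|1/p-1/2|\ge3/(2d)$ (Remark \ref{obstruction}). We do not settle the exponents between this range and \eqref{prange}.

As in \cite{Ca,CGT}, multiplier and maximal theorems follow.

\begin{corollary}\label{cor}
Let $\rho$ be as in Theorem \ref{main}, and fix $0\ne\phi\in C_c^\infty(0,\infty)$.
\begin{enumerate}[(i)]
\item If $\alpha>1/2$ and $\frac{2d}{d+1}\le p\le\frac{2d}{d-1}$, then $\|m\circ\rho\|_{M^p}\lesssim\sup_{t>0}\|\phi\,m(t\cdot)\|_{L^2_\alpha}$.
\item If $\nu>0$ and $2\le p\le\frac{2d}{d-1}$, then $\|\sup_{t>0}|(1-\rho(D)/t)_+^\nu f|\|_p\lesssim\|f\|_p$.
\end{enumerate}
\end{corollary}

Both theorems reduce to an estimate for thin shells.

\begin{proposition}\label{shell}
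Let $\rho$ and $p$ be as in Theorem \ref{main} or Theorem \ref{range}. Let $\Phi$ be supported in $[-1,1]$ with $\|\Phi\|_{C^2}\le1$. For $0<\delta\le1/2$ and $\epsilon>0$,
\[
\bigg\|\bigg(\int_0^\infty\Big|\Phi\Big(\frac{\rho(D)/t-1}\delta\Big)f\Big|^2\frac{dt}t\bigg)^{1/2}\bigg\|_p\lesssim\delta^{-\lambda(p)-\epsilon}\|f\|_p.
\]
\end{proposition}

This in turn rests on an analogue of Rubio de Francia's inequality \cite{RdF}, in which neither homogeneity nor regularity is assumed.

\begin{theorem}\label{nested}
Let $\Omega_0\subset\Omega_1\subset\cdots$ be convex subsets of the unit ball of $\R^d$. If $2\le p\le p_d$, $R\ge2$ and $f$ is supported in a ball $B$ of radius $R$, then
\[
\Big\|\Big(\sum_k|\one_{\Omega_k\setminus\Omega_{k-1}}(D)f|^2\Big)^{1/2}\Big\|_{L^p(B)}\le C_{d,\epsilon}R^\epsilon\|f\|_p .
\]
\end{theorem}

The proof goes through weighted $L^2$ inequalities. In Section \ref{s:weights} we majorize a given $L^d$ function by a weight whose averages over product sets are controlled in every affine frame. In Sections \ref{s:multi} and \ref{s:reverse} we show that each such weight satisfies a reverse square function estimate for all convex domains at once. The different shells can then be treated separately.

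The idea of extending each real variable to three dimensions and using the quaternionic Monge--Amp\`ere operator comes from \cite{O2}, which we know through the account in \cite{Te}. There the operator is paired with a conserved current for the wave equation. We have no such current for a rough surface, and the product inequality takes its place. We use no result of \cite{O1,O2,Te}. We also draw on Alesker's quaternionic calculus \cite{Al}, the translation argument of Bedford and Taylor \cite{BT}, an integration by parts of B\l ocki \cite{Bl}, the iteration in Guth's proof of the multilinear Kakeya inequality \cite{Gu}, and the broad--narrow method of Bourgain and Guth \cite{BG}.

\subsection*{Notation}
Implicit constants may depend on $d$, $p$, $\epsilon$ and, where they occur, on $\rho$ and $\lambda$. We write $\|f\|_w^2=\int|f|^2w$, and $\av w_Q$ for the mean of $w$ on $Q$. Fix an even function $\omega\approx(1+|x|)^{-d-1}$ with $\widehat\omega$ supported in the unit ball, and put $\omega_s=s^{-d}\omega(\cdot/s)$. Then $\omega_s*\omega_{s'}\lesssim\omega_{s'}$ for $s\le s'$. Also $|f|^2\lesssim|f|^2*\omega$ if $\widehat f$ is supported in a ball of radius $O(1)$.

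\section{Preliminaries on convex domains in $\R^d$}\label{s:convex}

\subsection*{An affinely invariant metric}
Let $\Omega$ be open and convex, and let $a$ run over the affine functions that are positive on $\Omega$. For $\xi,\eta\in\Omega$ put
\[
|v|_\xi=\sup_a\frac{|\nabla a\cdot v|}{a(\xi)},\qquad
\dd_\Omega(\xi,\eta)=\sup_a\Big|\log\frac{a(\xi)}{a(\eta)}\Big|.
\]
For bounded $\Omega$ these are a norm and a metric, the Thompson metric. By the separation theorem, $\{v:|v|_\xi<1\}$ is the Macbeath region $\{v:\xi\pm v\in\Omega\}$.

\begin{lemma}\label{metric}
\begin{enumerate}[(i)]
\item We have $|v|_\eta\le e^{\dd_\Omega(\xi,\eta)}|v|_\xi$, $|v|_\xi\le|v|/\dist(\xi,\partial\Omega)$, and
$e^{\dd_\Omega(\xi,\eta)}-1=\max(|\xi-\eta|_\xi,|\xi-\eta|_\eta)$.
\item An affine map of one open convex set into another does not increase distances. Moreover $\dd_{\Omega\cap\Omega'}=\max(\dd_\Omega,\dd_{\Omega'})$.
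\item If $\Omega$ is bounded, an $r'$-separated subset of a $\dd_\Omega$-ball of radius $r$ has at most $C(d,r,r')$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) and the first claim of (ii) follow from the definitions, since $\max(|t-1|,|t^{-1}-1|)=e^{|\log t|}-1$. The second claim of (ii) follows from (i) and the description of the unit ball. By (i), part (iii) is a volume count in a single norm.
\end{proof}

\subsection*{A partition of unity}
Let $\Omega$ be bounded and let $\{\xi_\theta\}$ be a maximal $\frac1{100}$-separated set for $\dd_\Omega$. Choose bump functions equal to $1$ where $|\xi-\xi_\theta|_{\xi_\theta}\le\frac1{50}$ and supported where $|\xi-\xi_\theta|_{\xi_\theta}\le\frac1{20}$, and divide them by their sum. By Lemma \ref{metric} this gives a boundedly overlapping partition of unity $\{\psi_\theta\}$ on $\Omega$, with uniform bounds on the derivatives of $\psi_\theta$ in the norm $|\cdot|_{\xi_\theta}$. By John's theorem there are matrices $\Lambda_\theta$ with $|\Lambda_\theta^Tv|\approx|v|_{\xi_\theta}$. Hence
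\begin{equation}\label{kernel}
|\check\psi_\theta(x)|\lesssim_N|\det\Lambda_\theta|^{-1}(1+|\Lambda_\theta^{-1}x|)^{-N}.
\end{equation}

\subsection*{Regularity of the distance function}
\begin{lemma}\label{reg}
If $(\Omega,A)$ is compatible, then on $\R^d\setminus\{0\}$ the function $\rho$ is locally Lipschitz and $\nabla\rho$ is locally of bounded variation.
\end{lemma}

\begin{proof}
Let $\{n\cdot\xi=b\}$ support $\Omega$ at $\xi_0$. By (C2), the equation $n\cdot t^{-A}\xi=b$ has a smooth solution $t=\rho_0(\xi)$ near $\xi_0$ with $\rho_0(\xi_0)=1$. The size of the neighbourhood and the $C^2$ bounds are uniform in $\xi_0$. Since $\rho_0(\xi)^{-A}\xi\notin\Omega$, we have $\rho\ge\rho_0$. By homogeneity it follows that, locally uniformly in $\xi\neq0$ and for small $h$,
\[
\rho(\xi+h)\ge\rho(\xi)-C|h|,\qquad\rho(\xi+h)+\rho(\xi-h)-2\rho(\xi)\ge-C|h|^2.
\]
So $\rho$ is locally Lipschitz and $\rho+C|\xi|^2$ is locally convex.
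\end{proof}

\section{An $L^d$ estimate for a class of weights}\label{s:weights}

We call a bounded continuous function $w>0$ on $\R^d$ \emph{admissible} if
\begin{equation}\label{adm}
\int_{[0,1]^d}w(\Lambda t)\,b_1(t_1)\cdots b_d(t_d)\,dt\le[w]\,L\inf_{t\in[0,1]^d}w(\Lambda t)
\end{equation}
for all affine maps $\Lambda$ of $\R^d$, possibly singular, all $L\ge1$, and all step functions $b_a:[0,1]\to[0,L]$ of integral $1$. Here $[w]$ denotes the best constant. The essential feature is the factor $L$ in place of $L^d$.

Affine changes of variables and restriction to hyperplanes do not increase $[w]$. Taking $L=1$ gives $\av w_P\le[w]\inf_Pw$ for every parallelepiped $P$. Hence, for every invertible matrix $\Lambda$,
\begin{equation}\label{A1}
w*\big(|\det\Lambda|^{-1}\omega(\Lambda^{-1}\cdot)\big)\lesssim[w]\,w.
\end{equation}

\begin{proposition}\label{weights}
Let $R\ge2$, and let $g\ge0$ be supported in $B(0,R)$ with $\|g\|_d\le1$. There is an admissible $w$ with
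\[
g*\omega\lesssim w,\qquad R^{-1}\le w\lesssim1,\qquad[w]+\|w\|_{L^d(B(0,R))}\lesssim\log R.
\]
\end{proposition}

\subsection*{The quaternionic Hessian}
Identify $\R^3$ with the span of $e_1=1$, $e_2=\mathbf i$, $e_3=\mathbf j$ in the quaternions $\HH$. We write points of $\R^{3d}\subset\HH^d$ as $q=(x,y)$, where $q_a=y_a+x_a\mathbf j$, $x\in\R^d$ and $y\in\mathbb C^d$. For a real function $u$ on $\R^{3d}$, regard $\nabla u$ as a column in $\HH^d$ and define the Hermitian matrix
\[
(Hu)_{ab}=\sum_{\alpha,\beta=1}^3e_\alpha\bar e_\beta\,\partial_{a\alpha}\partial_{b\beta}u .
\]
Then $\tr Hu=\Delta u$ and $H(F(u))=F'(u)Hu+F''(u)\nabla u(\nabla u)^*$. A Hermitian matrix $S$ is nonnegative if $c^*Sc\ge0$ for all $c\in\HH^d$. By the spectral theorem, it is then a sum of $\operatorname{rank}S$ matrices $\zeta\zeta^*$. If the real Hessian $\nabla^2u$ is nonnegative, so is $Hu$.

We call a continuous $u$ \emph{plurisubharmonic} (psh) if $Hu\ge0$ in distributions. This property is local. It is preserved by translations, convex combinations and locally uniform limits. It is also preserved by finite maxima, as one sees by mollifying and using the chain rule. Two examples are
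\begin{align}
H(-s^{-1/2})&=3s^{-5/2}(sI-qq^*)\ge0,&s&=1+|q|^2,\label{ex1}\\
H(\log s)&=4s^{-2}(sI-yy^*)\ge4s^{-2}I,&s&=1+|y|^2.\label{ex2}
\end{align}

View $\HH^d$ as $\mathbb C^{2d}$, with scalars acting on the right. The coordinates of $\zeta\wedge\zeta\mathbf j\in\bigwedge^2\mathbb C^{2d}$ are real-linear functions of the matrix $\zeta\zeta^*$. Taking wedge products, we obtain a symmetric $d$-linear form $\cD$ on Hermitian matrices with
\[
\cD(\zeta_1\zeta_1^*,\dots,\zeta_d\zeta_d^*)=\det\nolimits_{\mathbb C}Z\ge0.
\]
Here $Z$ is the quaternionic matrix with columns $\zeta_k$, acting on $\mathbb C^{2d}$; its determinant is the Study determinant. Up to a constant, $\cD$ is the mixed discriminant of \cite{Al}. It is nonnegative and monotone on nonnegative matrices. Moreover $\cD(I,\dots,I)>0$, and $\cD(S,\dots,S)=0$ if $S\ge0$ is singular. For smooth $u_0,\dots,u_d$ with $u_0$ compactly supported,
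\begin{equation}\label{ibp}
\int u_0\,\cD(Hu_1,Hu_2,\dots,Hu_d)=\int u_1\,\cD(Hu_0,Hu_2,\dots,Hu_d).
\end{equation}
To see this, we may assume that all $u_k$ have compact support. The symbol of $H$ is $-\zeta\zeta^*$, and if $\zeta_0+\dots+\zeta_d=0$, replacing $\zeta_1$ by $\zeta_0$ does not change $\det_{\mathbb C}Z$. So \eqref{ibp} follows by Fourier inversion.

\begin{lemma}\label{product}
Let $F\ge0$ be smooth on $\R^{3d}$, with $HF\le0$ and $|\nabla^2F|\lesssim R^8$. If $b_1,\dots,b_d$ are as in \eqref{adm} and $L\le R$, then
\[
\int_{[0,1]^d}F(t,0)\prod_ab_a(t_a)\,dt\lesssim L\log R\inf_{t\in[0,1]^d}F(t,0)+R^{-1}.
\]
\end{lemma}

\begin{proof}
Replacing $b_a$ by $(1+b_a)/2$, we may assume $b_a\ge1/2$. Let $\nu_a$ be the measure $b_a(t)\,dt$ on the segment $\Sigma=[0,1]\mathbf j\subset\R^3$, and let $U_a=\nu_a*(4\pi|\cdot|)^{-1}$. This function is harmonic off $\Sigma$, tends to $\infty$ at $\Sigma$, and satisfies
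\begin{equation}\label{Ubound}
U_a\lesssim L\log(2+1/\dist(\cdot,\Sigma)).
\end{equation}
Put $s_0=1/100$, and fix a nonnegative $\eta\in C_c^\infty(0,s_0)$ of integral $1$. For $s>0$ define
\[
\sigma_{a,s}=\eta(U_a-s)|\nabla U_a|^2\in C_c^\infty(\R^3\setminus\Sigma),\qquad
m(s)=\int F(q)\prod_a\sigma_{a,s}(q_a)\,dq.
\]

We claim that $m$ is concave. Write $\zeta_a=\nabla U_a(q_a)\in\HH$, $c_a=\zeta_a/|\zeta_a|^2$, $\Pi=\prod_a|\zeta_a|^2$ and $\vartheta=\prod_a\eta(U_a-s)$. Let $\vartheta_{ab}$ be the second derivative of $\vartheta$ with respect to $U_a$ and $U_b$. Almost everywhere, $\Pi\,\bar c_a(HF)_{ab}c_b$ equals the smooth expression
\[
\prod_{k\ne a}|\zeta_k|^2\,\Delta_{q_a}F\quad(a=b),\qquad
\prod_{k\ne a,b}|\zeta_k|^2\sum_{\alpha,\beta}(\bar\zeta_ae_\alpha)(\bar e_\beta\zeta_b)\partial_{a\alpha}\partial_{b\beta}F\quad(a\ne b).
\]
On the support of $\vartheta$ we have $\sum_\alpha\partial_{a\alpha}(\bar\zeta_ae_\alpha)=\Delta U_a=0$ and $\sum_\alpha\bar\zeta_ae_\alpha\partial_{a\alpha}U_a=|\zeta_a|^2$, together with the conjugate identities. In both cases, two integrations by parts therefore give $\int\vartheta\,\Pi\,\bar c_a(HF)_{ab}c_b=\int F\,\Pi\,\vartheta_{ab}$. Summing over $a$ and $b$,
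\[
m''(s)=\int\vartheta\,\Pi\,c^*(HF)c\le0 .
\]

Since $m\ge0$, it follows that $m(T)\le(T/s_0)m(s_0)$ for $T\ge s_0$. The function $\sigma_{a,s_0}$ is supported in $\{2\le|z|\le9\}$, so it is $O(1)$. As $F$ is nonnegative and superharmonic, $m(s_0)\lesssim F(t,0)$ for every $t\in[0,1]^d$.

Now take $T=CL\log R$. If $C$ is large, \eqref{Ubound} shows that $\{U_a>T\}$ lies within $R^{-20}$ of $\Sigma$. Let $N''=\eta$, with $N=0$ on $(-\infty,0]$. Then
\[
\Delta N(U_a-T)=\sigma_{a,T}-\nu_a,\qquad\|N(U_a-T)\|_1\lesssim R^{-10}.
\]
In particular $\sigma_{a,T}$ has integral $1$. Replacing the $\sigma_{a,T}$ by the $\nu_a$ one at a time, we get $|m(T)-\int F\,d\nu_1\cdots d\nu_d|\lesssim R^{-2}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}]
\emph{Step 1: an obstacle problem.} For $n\in\mathbb Z^d$ let $g_n$ be the supremum of $g*\omega$ on $n+[0,1]^d$. Then $\sum g_n^d\lesssim1$, and $g_n\lesssim R^{-1}$ for $|n|>2R$. Fix a nonnegative $\beta\in C_c^\infty(\R^{3d})$ equal to $1$ on $B(0,d+1)$, and put
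\[
\phi(q)=-\sum_{|n|\le2R}g_n\,\beta(q-(n,0)).
\]
Then $\|\phi\|_{C^2}\lesssim1$ and $\int|\nabla^2\phi|^d\lesssim1$. Let $\varphi$ be the supremum of all psh functions $u\le\phi$. Comparison with constants and with \eqref{ex1} gives
\begin{equation}\label{decay}
0\le-\varphi\lesssim\min(1,R/|q|).
\end{equation}
If $u$ is a competitor, so is $u(\cdot+h)-C|h|$. Thus $\varphi$ is Lipschitz. It is then a locally uniform limit of finite maxima of competitors, so it is psh. The function $\frac12(\varphi(\cdot+h)+\varphi(\cdot-h))-C|h|^2$ is also a competitor, which gives $\nabla^2\varphi\le CI$. Since $\Delta\varphi\ge0$, we obtain $|\nabla^2\varphi|\lesssim1$.

At almost every $q_0$, the function $\varphi$ has a second order Taylor polynomial $P$, and $HP=H\varphi(q_0)\ge0$. If $\varphi(q_0)=\phi(q_0)$, then $H\varphi(q_0)\le H\phi(q_0)$. If $\varphi(q_0)<\phi(q_0)$, we claim that $H\varphi(q_0)$ is singular. Otherwise
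\[
P'=P-\tau|q-q_0|^2+\tau r^2/2
\]
is psh for some $\tau>0$. For small $r$ we have $P'\le\phi$ on $B(q_0,r)$ and $P'<\varphi$ near $\partial B(q_0,r)$. Replacing $\varphi$ by $\max(\varphi,P')$ on this ball gives a competitor that exceeds $\varphi$ at $q_0$, which is impossible. We conclude that
\begin{equation}\label{mass}
\int\cD(H\varphi,\dots,H\varphi)\lesssim\int|\nabla^2\phi|^d\lesssim1.
\end{equation}

\emph{Step 2: the $L^d$ bound.} Let $\chi$ be smooth and zero on $(-\infty,1/R]$, with $\chi^{(d)}$ nondecreasing and equal to $1$ on $[2/R,\infty)$. By \eqref{decay}, $\chi(-\varphi)$ is supported in a ball $B(0,CR^2)$. Choose $C'$ so that $v=\log(1+|y|^2)-C'\log R$ is negative on the double of this ball. Put
\[
I_k=\int\chi^{(k)}(-\varphi)\,\cD(\underbrace{H\varphi,\dots,H\varphi}_{k},\underbrace{Hv,\dots,Hv}_{d-k}),\qquad0\le k\le d.
\]
For $k<d$ we have $H(\chi^{(k)}(-\varphi))\ge-\chi^{(k+1)}(-\varphi)H\varphi$. Apply \eqref{ibp} with $u_0=\chi^{(k)}(-\varphi)$ and $u_1=v$. Since $-C'\log R\le v\le0$ on the support of $u_0$, we get $I_k\le C'(\log R)I_{k+1}$. This computation is valid for mollifications of $\varphi$, and the inequality passes to $\varphi$ by bounded convergence. By \eqref{ex2} and \eqref{mass},
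\begin{equation}\label{Ld}
\int_{|y|\le1}(-\varphi-2/R)_+^d\,dx\,dy\lesssim I_0\lesssim(\log R)^dI_d\lesssim(\log R)^d .
\end{equation}
Let $\Psi$ be the convolution of $-\varphi$ with a smooth probability density supported in the unit ball. Define
\[
w(x)=\Psi(x,0)+R^{-1}.
\]
Since $\varphi\le\phi$, we have $g*\omega\lesssim w$. The bounds on $w$ and on its $L^d$ norm follow from \eqref{decay}, \eqref{Ld} and Jensen's inequality.

\emph{Step 3: admissibility.} Let $\Lambda t=x_0+\Lambda_0t$. Since $R^{-1}\le w\lesssim1$, we may assume $L\le R$ in \eqref{adm}. Suppose first that some column of $\Lambda_0$ is longer than $R^4$. Then the set of $t$ with $|\Lambda t|\le R^2$ has mass $O(LR^{-2})$ for the density $\prod b_a$, and $w(\Lambda t)\lesssim R^{-1}$ off this set. So the left side of \eqref{adm} is $O(R^{-1})$, which suffices. Otherwise put $F(x,y)=\Psi(x_0+\Lambda_0x,\Lambda_0y)$. Then $HF=\Lambda_0^T(H\Psi)\Lambda_0\le0$ and $|\nabla^2F|\lesssim R^8$, so Lemma \ref{product} applies.
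\end{proof}

\section{Weighted multilinear estimates}\label{s:multi}

We first pass from product sets to arbitrary sets. The result is a weighted inequality of Loomis--Whitney type.

\begin{lemma}\label{LW}
For each $\epsilon>0$ there is $C$ with the following property. Let $w$ be admissible and $K\ge2$. Divide a parallelepiped $P$ into $K^d$ congruent cells $P_z$, $z\in\{0,\dots,K-1\}^d$. If $G_j(z)\ge0$ does not depend on $z_j$, then
\[
\sum_z\av w_{P_z}\min_{1\le j\le d}G_j(z)\le C[w]^CK^\epsilon\av w_P\sum_{j=1}^d\sum_zG_j(z).
\]
\end{lemma}

\begin{proof}
Let $S$ be a large integer depending on $\epsilon$, and put $J=S^2$, $N=S^3$. After enlarging $P$ by a bounded factor, which multiplies $\av w_P$ by at most $[w]$, we may assume $K=k^N$ with $k$ an integer. Normalize $\av w_P=1$. Let $\pi_j$ delete the $j$th coordinate. By integrating over the level sets of $\min_jG_j$, it suffices to bound $\sum_{z\in E}\av w_{P_z}$ by $C[w]^CK^{1+\epsilon}\max_j\#\pi_jE$ for every set $E$. Cells with mean at most $1$ contribute at most $K\#\pi_1E$, and all means are at most $K^d$. After a dyadic decomposition, it therefore suffices to prove
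\begin{equation}\label{LWgoal}
\min_{z\in E}\av w_{P_z}\le C[w]^CK^{(d^2+4)/S}\,\frac{K\max_j\#\pi_jE}{\#E}.
\end{equation}
Below, $\cL$ denotes quantities between $1$ and $C(\log K)^C$.

\emph{Uniformization.} Write the coordinates in base $k$, with the leading digit first. For $0\le i\le N$, call two points $(j,i)$-equivalent if they have the same image under $\pi_j$ and their $j$th coordinates share the first $i$ digits. By pigeonholing, there are powers of two $n_{j,i}$ and a set $E_1\subset E$ with $\#E_1\ge\#E/\cL$, such that each $(j,i)$-class of $E$ meeting $E_1$ has size in $(n_{j,i}/2,n_{j,i}]$. There are at most $2\#E/n_{j,i}$ such classes.

With a larger $\cL$, repeatedly delete from $E_1$ any $(j,i)$-class with fewer than $n_{j,i}/\cL$ remaining points. This removes at most half of $E_1$. In the remaining set $E'$, every $(j,i)$-class has size between $n_{j,i}/\cL$ and $n_{j,i}$.

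The numbers $\kappa_{j,i}=n_{j,i}k^{i-N}$ satisfy $\kappa_{j,i+1}\le k\kappa_{j,i}$, $\kappa_{j,N}=1$, and
\[
\kappa_{j,0}\ge\kappa:=\frac{\#E_1}{K\max_l\#\pi_lE}\in\Big[\frac1{\cL K},1\Big].
\]
For $0\le m<J$ let $i_{j,m}$ be the least $i$ with $\kappa_{j,i}\ge\kappa^{1-m/J}$, and let $i_{j,J}=N$. These indices cut the digits of the $j$th coordinate into $J$ possibly empty \emph{blocks}. Across each block, $\kappa_{j,i}$ grows by a factor of at most $k\kappa^{-1/J}$. Blocks with index outside $1,\dots,J$ are taken to be empty.

Let $X$ be uniformly distributed on $E'$. Given $\pi_jX$ and the first $m$ blocks of $X_j$, the law of the next block is at most
\[
L=\cL k\kappa^{-1/J}
\]
times the uniform law. By averaging, this remains true if only part of $\pi_jX$ is given.

\emph{Revealing the blocks.} For $\bm\in\mathbb Z^d$, let $Q(\bm)\subset P$ be the random parallelepiped determined by the first $m_j$ blocks of $X_j$, $1\le j\le d$. Let $h_j(\bm)$ be the conditional entropy of block $m_j+1$ of $X_j$ given $Q(\bm)$. Write $\bm^+$ for $\bm$ with all entries increased by one, and $\bm^{j}$ for $\bm$ with all entries except the $j$th increased by one.

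Given $Q(\bm)=Q$, let $\nu$ be the law of $Q'=Q(\bm^+)$, and let $\bar\nu$ be the product of its $d$ marginals. By Jensen's inequality and \eqref{adm},
\[
\sum_{Q'}\nu(Q')\log\frac{\av w_{Q'}\bar\nu(Q')}{\nu(Q')}\le\log\sum_{Q'}\av w_{Q'}\bar\nu(Q')\le\log\big([w]L\av w_Q\big).
\]
The sum $\sum\nu\log(\nu/\bar\nu)$ is the sum of the marginal entropies minus the entropy of $\nu$. By the chain rule, the mean of the latter is at least $\sum_jh_j(\bm^j)$. Hence
\[
\mathbb E\log\av w_{Q(\bm^+)}\le\mathbb E\log\av w_{Q(\bm)}+\log([w]L)+\sum_j\big(h_j(\bm)-h_j(\bm^j)\big).
\]
Sum this over $\bm=(t-s_1,\dots,t-s_d)$, $0\le t<J+S$, and average over $s\in\{0,\dots,S-1\}^d$. Each such path leads from $P$ to the cell $P_X$.

For fixed $t$ and $s_j$, the laws of $\bm$ and $\bm^j$ differ by at most $d/S$ in total variation. Also $h_j$ lies between $0$ and the logarithm of the number of values of the block in question, and these logarithms sum over $t$ to $\log K$. Therefore
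\[
\mathbb E\log\av w_{P_X}\le(J+S)\log\big([w]\cL k\kappa^{-1/J}\big)+\frac{d^2}S\log K .
\]
Since $k^{J+S}\le K^{2/S}$ and $\kappa^{-S/J}\le(\cL K)^{1/S}$, this gives \eqref{LWgoal}.
\end{proof}

\begin{lemma}\label{broad}
Let $M\ge d$ and $K\ge2$ be integers, $0<h<1$ and $R\ge K$. Let $u_1,\dots,u_M$ be unit vectors, any $d$ of which have determinant at least $h^d$ in modulus. Suppose that $f_k\in L^2$ has compact Fourier support, and that
\begin{equation}\label{flat}
|u_k\cdot(\xi-\eta)|\le C_0\big(|\xi-\eta|/K+1/R\big)\qquad(\xi,\eta\in\supp\widehat f_k).
\end{equation}
For admissible $w$ put $I(s)=\int\prod_{k}(|f_k|^2*\omega_s)^{1/M}w$. Then
\[
I(s)\le C[w]^Ch^{-d}K^{(d^2+1)/M}I(Ks),\qquad1\le s\le R/K,
\]
where $C$ depends only on $d$, $M$ and $C_0$.
\end{lemma}

\begin{proof}
We may assume $f_k\ne0$. By \eqref{flat}, $g_k=|f_k|^2*\omega_s$ has Fourier support in $\{|u_k\cdot\xi|\le2C_0/(Ks)\}$. Hence
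\[
g_k^*(x):=\sup_{|t|\le Ks}g_k(x+tu_k)\lesssim\int g_k(x+Kst\,u_k)(1+|t|)^{-d-3}\,dt.
\]
Let $Q$ be a cube of side $Ks$, let $Q^*=3dQ$, and let $\bar g_k$ be the value of $|f_k|^2*\omega_{Ks}$ at the centre of $Q$. Then $\av{g_k^*}_{Q^*}\lesssim\bar g_k$, and $g_k\lesssim K^d\bar g_k$ on $Q$. We use the last bound for the $d-1$ largest of the ratios $g_k/\bar g_k$ and obtain, on $Q$,
\[
\prod_k(g_k/\bar g_k)^{1/M}\lesssim K^{d^2/M}\Big(1+\sum_{\#\mathcal J=d}\ \min_{k\in\mathcal J}g_k/\bar g_k\Big).
\]
Fix $\mathcal J$, and cover $Q$ by nonoverlapping parallelepipeds $P\subset Q^*$ with edges $Ks\,u_k$, $k\in\mathcal J$. Apply Lemma \ref{LW} to each $P$, with $\epsilon=1/M$. For $G_k(z)$ take the supremum of $g_k/\bar g_k$ over the row of cells through $P_z$ in the direction $u_k$. Since $g_k$ varies by a bounded factor on balls of radius $ds$, we have $G_k(z)\lesssim g_k^*/\bar g_k$ on $P_z$. Also $\av w_P\lesssim h^{-d}\av w_{Q^*}\le h^{-d}[w]\av w_Q$. Summing over $P$ gives
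\[
\int_Q\min_{k\in\mathcal J}(g_k/\bar g_k)\,w\lesssim[w]^Ch^{-d}K^{1/M}\int_Qw .
\]
Since $|f_k|^2*\omega_{Ks}\approx\bar g_k$ on $Q$, the lemma follows by summing over a tiling by cubes $Q$.
\end{proof}

\section{A weighted reverse square function estimate}\label{s:reverse}

In this section $\Omega$ is any bounded open convex set. A finite family of functions $f_i\in L^2$ and points $\xi_i\in\Omega$ is \emph{$r$-adapted} to $\Omega$ if, for each $i$, the support of $\widehat f_i$ lies within $\dd_\Omega$-distance $r$ of $\xi_i$, and at most $r$ of the points lie within $\dd_\Omega$-distance $1$ of $\xi_i$. Constants here may depend on $r$, but not on $\Omega$.

\begin{proposition}\label{reverse}
Let $d\ge1$, $r\ge1$ and $\epsilon>0$. There is $C$ such that
\[
\Big\|\sum_if_i\Big\|_w^2\le C[w]^CR^\epsilon\sum_i\|f_i\|_w^2
\]
for every admissible $w$ and every $r$-adapted family with $\dist(\xi_i,\partial\Omega)\ge\diam(\Omega)/R$.
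\end{proposition}

For $d=1$ the family has $O(\log R)$ members, and Cauchy--Schwarz suffices. So let $d\ge2$, and assume the proposition in dimension $d-1$. Let $\pi$ be the orthogonal projection onto a hyperplane $V$. On each translate of $V$, the weight is admissible and $f_i$ has Fourier support in $\pi(\supp\widehat f_i)$. By Fubini's theorem, the inequality thus holds in $\R^d$ whenever the projected supports and points satisfy the hypotheses for a domain in $V$. We call this the \emph{cylindrical estimate}.

Write $\Omega^\circ=\{\ell:\ell\cdot\xi\le1\text{ for all }\xi\in\Omega\}$. The next lemma treats pieces whose normals lie near a hyperplane.

\begin{lemma}\label{narrow}
Let $\Omega\supset B(0,1)$, $0<t<1$ and $|e|=1$. Let $(f_i,\xi_i)$ be $r$-adapted, with all points and Fourier supports in $B(0,r)$, and with $\xi_i\in(1-t)\Omega$. Suppose that there are $\ell_i\in\Omega^\circ$ with $1-\ell_i\cdot\xi_i\le rt$ and $|\ell_i\cdot e|\le rt$. Then
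\[
\Big\|\sum_if_i\Big\|_w^2\lesssim[w]^Ct^{-\epsilon}\sum_i\|f_i\|_w^2 .
\]
\end{lemma}

\begin{proof}
We use the cylindrical estimate twice. Let $\Omega'=\Omega\cap B(0,2r)$. By Lemma \ref{metric}(ii) the family is $O(1)$-adapted to $\Omega'$, and $\dist(\xi_i,\partial\Omega')\ge t$. Let $\pi$ project onto $e^\perp$. Choose a maximal $1$-separated subset of the points $\pi\xi_i$ in the metric of $\pi\Omega'$, and assign each $i$ to a chosen point within distance $1$. The cylindrical estimate separates the resulting groups at a cost $C[w]^Ct^{-\epsilon/2}$.

Consider one group, with centre $\pi\xi_0$, and put $\ell=\ell_0$. The affine function $a(\eta)=1+2r^2t-\ell\cdot\eta$ is positive on $\pi\Omega'$ and is $O(t)$ at $\pi\xi_0$. So for some $C_1\ge1$,
\[
0<1-\ell\cdot\xi\le a(\pi\xi)\le C_1t
\]
at all points and on all Fourier supports of the group. If $C_1t>1/2$, the family has $O(1)$ members. Otherwise $|\ell|\approx1$, and
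\[
\Omega''=\{\xi\in\Omega':1-\ell\cdot\xi<2C_1t\}
\]
lies in a slab of width $O(t)$ parallel to $\ell^\perp$. By Lemma \ref{metric}(ii) the group is $O(1)$-adapted to $\Omega''$, and $\dist(\xi_i,\partial\Omega'')\ge t$.

Let $\pi'$ project onto $\ell^\perp$. Suppose that $\pi'\xi_i$ and $\pi'\xi_j$ are within distance $1$ in $\pi'\Omega''$, and put $v=\xi_j-\xi_i$. By Lemma \ref{metric}(i), $\pi'(\xi_i\pm v/2)\in\pi'\Omega''$. So the points $\xi_i\pm v/2$ lie within Euclidean distance $O(t)$ of $\Omega$. For every $\ell'\in\Omega^\circ$ this gives
\[
|\ell'\cdot v|/2\le1-\ell'\cdot\xi_i+O(t)\lesssim1-\ell'\cdot\xi_i .
\]
The same holds at $\xi_j$, so $\dd_\Omega(\xi_i,\xi_j)\lesssim1$. By Lemma \ref{metric}(iii) there are $O(1)$ such $j$ for each $i$. The cylindrical estimate for $\pi'\Omega''$ now separates the members of the group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reverse}]
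\emph{Step 1: normalization.} Fix $W\ge1$. Let $\Gamma(R)$ be the best constant in the inequality over all $\Omega$, all weights with $[w]\le W$, and all $r$-adapted families for which there is a base point $o\in\Omega$ with
\begin{equation}\label{base}
a(o)/R\le a(\xi_i)\le(d+15)\,a(o)
\end{equation}
for all positive affine functions $a$ on $\Omega$. Under the hypothesis of the proposition, \eqref{base} holds with $2R$ in place of $R$ and with $o$ the centroid. So it suffices to prove $\Gamma(R)\le CW^CR^{4\epsilon}$ when $\epsilon=1/N$, $N\in\mathbb N$.

The problem is affinely invariant. By John's theorem we may take $o=0$ and $|v|_0\le|v|\le\sqrt d\,|v|_0$. Then $B(0,1)\subset\Omega$, and all points and Fourier supports lie in $B(0,C)$. Let $\mu(\xi)=\max_{\ell\in\Omega^\circ}\ell\cdot\xi$, so that $1-\mu(\xi_i)\ge1/R$. For dyadic $R$, let $\Gamma'(R)$ be the best constant under the further condition $1-\mu(\xi_i)\le2/R$. By Cauchy--Schwarz,
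\begin{equation}\label{dyadic}
\Gamma(R)\le\sum_{1\le R'\le2R,\ R'\text{ dyadic}}\Gamma'(R').
\end{equation}
Consider a family of this second kind. Then $1-\mu\approx1/R$ on the Fourier supports. There are $O(R^d)$ members, so $\Gamma'(R)\lesssim R^d$.

Below, $B$ denotes quantities $CW^C$ with $C$ depending only on $d$, $r$ and $\epsilon$. Choose an integer $h^{-1}\approx(C_0W^{C_0})^N$, with $C_0$ so large that $Bh^\epsilon\le1/4$ for each of the finitely many $B$ that occur. Put
\[
M=N(d^2+1),\qquad K=h^{-dN},\qquad h_1=K^{-N},
\]
and assume $R\ge1/h_1$.

\emph{Step 2: clusters.} For $t\in\{h_1,h\}$, let $\dd_t$ be the metric of $(1-t)^{-1}\Omega$. Then $\dd_h\le\dd_{h_1}\le\dd_\Omega$. A \emph{$t$-cluster} is a set $\sigma$ of indices whose points lie within $\dd_t$-distance $2$ of one of them, called $\xi_\sigma$. We put $f_\sigma=\sum_{i\in\sigma}f_i$. If $a$ is a positive affine function on $\Omega$ with $a(0)=1$, then
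\[
\tfrac12a(\xi_i)\le(1-t)a(\xi_i)+t=a((1-t)\xi_i)\le2tR\,a(\xi_i).
\]
Also $\dd_\Omega((1-t)\xi_i,(1-t)\xi_\sigma)\le2$ for $i\in\sigma$. Since $2e^2<15$, the cluster satisfies \eqref{base} with base point $(1-t)\xi_\sigma$ and parameter $15tR$. Thus
\begin{equation}\label{rescale}
\|f_\sigma\|_w^2\le\Gamma(15tR)\sum_{i\in\sigma}\|f_i\|_w^2.
\end{equation}
Using a maximal $1$-separated set for $\dd_{h_1}$, partition the indices into $h_1$-clusters $\tau$ of radius $1$. There are $O(h_1^{-d})$ of them.

\emph{Step 3: ridges.} Consider the convex set of approximate normals
\[
\mathcal N_\tau=\{\ell\in\Omega^\circ:1-\ell\cdot\xi_\tau\le Ch_1\}.
\]
The functions $\xi\mapsto1-(1-h_1)\ell\cdot\xi$, $\ell\in\Omega^\circ$, are positive on $(1-h_1)^{-1}\Omega$. Hence, if $C$ is large, $\mathcal N_\tau$ is nonempty and contains every $\ell\in\Omega^\circ$ with $\ell\cdot\xi=\mu(\xi)$ for some $\xi\in\supp\widehat f_\tau$. Call $\tau$ a \emph{ridge} if $\mathcal N_\tau$ meets one of the $O(K)$ hyperplanes
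\[
\{\ell:dK\ell_i=k\ell_j\},\qquad i\ne j,\quad k\in\mathbb Z,\quad|k|\le dK.
\]
For each hyperplane, apply Lemma \ref{narrow} with $t=h_1$ in the domain $(1-h_1)^{-1}\Omega$. Since $K=h_1^{-\epsilon}$, we obtain
\begin{equation}\label{ridge}
\Big\|\sum_{\tau\text{ ridge}}f_\tau\Big\|_w^2\le Bh_1^{-2\epsilon}\sum_\tau\|f_\tau\|_w^2.
\end{equation}

Call the other clusters $\tau$ \emph{flat}. For these, $\mathcal N_\tau$ lies in one component of the complement of the hyperplanes. So the directions of its elements are within $1/K$ of one of them, $u_\tau$. If $\xi,\eta\in\supp\widehat f_\tau$ and $\ell\in\Omega^\circ$ satisfies $\ell\cdot\xi=\mu(\xi)$, then $|\ell|\approx1$ and $\ell\cdot(\eta-\xi)\le1-\mu(\xi)\lesssim1/R$. By symmetry, $f_\tau$ and $u_\tau$ satisfy \eqref{flat}.

\emph{Step 4: broad and narrow parts.} Using a maximal $1$-separated subset of their centres for $\dd_h$, group the flat $\tau$ into $h$-clusters $\sigma$. Tile $\R^d$ by cubes $Q$ of side $1/h$.

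For each $Q$ we select flat clusters $\tau_1,\tau_2,\dots$ in turn. Say that $\tau$ is \emph{captured} if $u_\tau$ is within $h$ of the span of at most $d-1$ of the directions already selected. At each step select an uncaptured $\tau$ that maximizes $\sup_Q|f_\tau|$. Stop after $M$ steps, or when every flat $\tau$ is captured. Let $\mathcal S_Q$ be the set of $\sigma$ that contain a captured $\tau$.

Each uncaptured $\tau$ satisfies $\sup_Q|f_\tau|\le\prod_k\sup_Q|f_{\tau_k}|^{1/M}$. So on $Q$,
\begin{equation}\label{bn}
\Big|\sum_\sigma f_\sigma\Big|^2\lesssim\Big|\sum_{\sigma\in\mathcal S_Q}f_\sigma\Big|^2+h_1^{-C}\sum_{\tau_1,\dots,\tau_M}\prod_{k=1}^M(|f_{\tau_k}|^2*\omega)^{1/M}.
\end{equation}
The last sum runs over the $O(h_1^{-dM})$ tuples whose directions satisfy the determinant condition of Lemma \ref{broad}.

Choose functions $\psi_Q$ with Fourier support in $B(0,h/2)$, with $|\psi_Q|\ge1$ on $Q$, and with $\sum_Q|\psi_Q|^2\lesssim1$. By Lemma \ref{metric}(i), the family $(\psi_Qf_\sigma,\xi_\sigma)$ is $O(1)$-adapted to $(1-h)^{-1}\Omega$. If $\tau\subset\sigma$ and $\ell\in\mathcal N_\tau$, then $1-(1-h)\ell\cdot\xi$ is $O(h)$ at $\xi_\tau$, and hence at $\xi_\sigma$. So $\mathcal S_Q$ is a union of at most $2^M$ families to which Lemma \ref{narrow} applies with $t=h$. This gives
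\begin{equation}\label{narrowpart}
\sum_Q\int_Q\Big|\sum_{\sigma\in\mathcal S_Q}f_\sigma\Big|^2w\le Bh^{-\epsilon}\sum_\sigma\|f_\sigma\|_w^2.
\end{equation}

To each product in \eqref{bn} we apply Lemma \ref{broad} $\lfloor\log R/\log K\rfloor$ times. Each application costs $Bh^{-d}K^\epsilon\le K^{3\epsilon}$. Therefore
\[
I(1)\lesssim K^dR^{3\epsilon}I(R)\le K^dR^{3\epsilon}\sum_k\int(|f_{\tau_k}|^2*\omega_R)\,w .
\]
Now $(f_i\bar f_j)*\omega_R=0$ unless the Fourier supports of $f_i$ and $f_j$ come within $1/R$ of each other. In that case $\dd_\Omega(\xi_i,\xi_j)\lesssim1$ by Lemma \ref{metric}(i). Hence $|f_\tau|^2*\omega_R\lesssim\sum_i|f_i|^2*\omega_R$, and by \eqref{A1} each of the last integrals is $O(W\sum_i\|f_i\|_w^2)$.

\emph{Step 5: induction on scales.} Combining this with \eqref{rescale}--\eqref{narrowpart}, we get for $R\ge1/h_1$
\[
\Gamma'(R)\le Bh_1^{-2\epsilon}\Gamma(15h_1R)+Bh^{-\epsilon}\Gamma(15hR)+h_1^{-C}R^{3\epsilon}.
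\]
We claim that $\Gamma'(R)\le YR^{4\epsilon}$, where $Y=2h_1^{-C}$. For $R<1/h_1$ this follows from the trivial bound, if $C$ is large. If the claim holds below $R$, then \eqref{dyadic} gives $\Gamma(15tR)\lesssim Y(tR)^{4\epsilon}$ for $t=h_1,h$. So
\[
\Gamma'(R)\le\big(Bh_1^{2\epsilon}+Bh^{3\epsilon}+\tfrac12\big)YR^{4\epsilon}\le YR^{4\epsilon}.
\]
Since $Y\le CW^C$, the proposition follows from \eqref{dyadic}.
\end{proof}

\section{Littlewood--Paley inequalities}

\subsection*{Nested convex sets}
We begin with a forward square function estimate.

\begin{lemma}\label{forward}
Let $\{\psi_\theta\}$ be a family of $R^{O(1)}$ functions that satisfy \eqref{kernel} and $\sum_\theta|\psi_\theta|^2\lesssim\log R$. If $w$ is as in Proposition \ref{weights}, then
$\sum_\theta\|\psi_\theta(D)f\|_w^2\lesssim R^\epsilon\|f\|_w^2$,
provided each $\psi_\theta$ is supported in a translate of $\{v:|\Lambda_\theta^Tv|\le C\}$.
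\end{lemma}

\begin{proof}
Let $w_\theta$ be the left side of \eqref{A1} with $\Lambda=\Lambda_\theta$. Then $\|\psi_\theta(D)f\|_w^2\lesssim\int|\psi_\theta(D)f|^2w_\theta$. By \eqref{A1}, we have $w_\theta(x)\le Bw(x')$ whenever $|\Lambda_\theta^{-1}(x-x')|\le R^\epsilon$, where $B=C[w]R^{(d+1)\epsilon}$. Hence, on the set $\{w_\theta>Bs\}$,
\[
|\psi_\theta(D)f|\le|\psi_\theta(D)(f\one_{\{w>s\}})|+|f|*e_\theta ,
\]
where $e_\theta$ is the restriction of $|\check\psi_\theta|$ to $\{|\Lambda_\theta^{-1}x|>R^\epsilon\}$. By \eqref{kernel}, $\|e_\theta\|_1\lesssim_NR^{-N}$ for all $N$. We square, integrate in $x$ and $s$, and use Plancherel's theorem:
\[
\sum_\theta\int|\psi_\theta(D)f|^2w_\theta\lesssim B\log R\int_0^\infty\!\!\int_{\{w>s\}}|f|^2\,dx\,ds+R^{-1}\|f\|_2^2\lesssim B\log R\,\|f\|_w^2 .
\]
As $\epsilon$ is arbitrary, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nested}]
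By interpolation with $L^2$ we may take $p=p_d$. We may also take the $\Omega_k$ open. Put $\delta=R^{-2d}$. The shells $\Omega_k\setminus\Omega_{k-1}$ of volume at most $\delta$ contribute $O(\delta^{1/2}\|f\|_1)$ to the square function at each point, and so $O(\|f\|_p)$ to its norm in $L^p(B)$. We keep only the remaining $O(1/\delta)$ values of $k$.

Let $\Theta_k$ be the part of the partition of unity for $\Omega_k$ with $\dist(\xi_\theta,\partial\Omega_k)\ge\delta$. It has $O(\delta^{-d})$ members. Let $\Theta_k'$ consist of those $\theta\in\Theta_k$ with $\supp\psi_\theta\not\subset\Omega_{k-1}$. Put
\[
\chi_k=\sum_{\theta\in\Theta_k}\psi_\theta,\qquad\chi_k'=\sum_{\theta\in\Theta_k'}\psi_\theta,\qquad m_k=(1-\chi_{k-1})\chi_k'.
\]
Then $m_k=\one_{\Omega_k\setminus\Omega_{k-1}}$ except within $2\delta$ of $\partial\Omega_k\cup\partial\Omega_{k-1}$, a set of volume $O(\delta)$. So replacing the indicator functions by the $m_k$ again causes a pointwise error $O(\delta^{1/2}\|f\|_1)$.

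We claim that each $\xi$ lies in $O(\log R)$ of the sets $\supp\psi_\theta$, $\theta\in\bigcup_k\Theta_k'$. The regions $M_k=\{v:\xi\pm v\in\Omega_k\}$ increase with $k$. Suppose that $\xi\in\Omega_{k-1}\cap\supp\psi_\theta$ with $\theta\in\Theta_k'$. Then $\delta^d\lesssim|M_k|\lesssim1$, and there is $v$ with $8v\in\overline{M_k}$ and $\xi+v\notin\Omega_{k-1}$. Choose $\ell$ with $\ell\cdot v=1$ and $\ell\cdot u<1$ for all $u\in M_{k-1}$. Let $v'$ maximize $\ell\cdot v'$ on $\overline{M_k}$. Then $\frac34v'+\frac14M_k\subset M_k\setminus M_{k-1}$, so
\[
|M_{k-1}|\le(1-4^{-d})|M_k|.
\]
This can happen for only $O(\log R)$ values of $k$. At most one $k$ has $\xi\in\Omega_k\setminus\Omega_{k-1}$, and the claim follows.

Let $g\ge0$ be supported in $B$ with $\|g\|_d=1$, and let $w$ be given by Proposition \ref{weights}. By Proposition \ref{reverse} and Lemma \ref{forward}, $\chi_{k-1}(D)$ has norm $O(R^\epsilon)$ on $L^2(w)$. By the same two results and the claim,
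\[
\sum_k\|\chi_k'(D)f\|_w^2\lesssim R^\epsilon\sum_k\sum_{\theta\in\Theta_k'}\|\psi_\theta(D)f\|_w^2\lesssim R^{2\epsilon}\|f\|_w^2 .
\]
The $m_k$ are supported in the unit ball, and $g*\omega\lesssim w$. Since $(p_d/2)'=d$, we conclude that
\[
\int\sum_k|m_k(D)f|^2g\lesssim\sum_k\|m_k(D)f\|_w^2\lesssim R^{4\epsilon}\|f\|_{p_d}^2\|w\|_{L^d(B)}\lesssim R^{5\epsilon}\|f\|_{p_d}^2 .
\]
The theorem follows by duality.
\end{proof}

\subsection*{Summation over dyadic scales}
Fix a real $\beta\in C_c^\infty(\R^d)$ equal to $1$ near $0$. Put $Q_n=\beta(2^{-nA}D)$ and $P_n=Q_n-Q_{n-1}$. For a kernel $\cK$ write $\cK^n(x)=2^{n\tr A}\cK(2^{nA^T}x)$. We use the standard nonisotropic theory \cite{Ri,SW}. For $1<p<\infty$ and Hilbert space valued functions,
\[
\Big\|\Big(\sum_n|P_nf|^2\Big)^{1/2}\Big\|_p\approx\|f\|_p,\qquad\Big\|\sum_nP_nf_n\Big\|_p\lesssim\Big\|\Big(\sum_n|f_n|^2\Big)^{1/2}\Big\|_p ,
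\]
and $\mathcal Mf=\sup_n|f|*\omega^n$ is bounded on $L^p$. The next lemma is a variant of a theorem of Seeger \cite{Se2}.

\begin{lemma}\label{scales}
Let $\cK$ be a bounded kernel supported in $B(0,2R)$, $R\ge1$, whose values are operators between two Hilbert spaces. Let $N_p$ be the norm of convolution with $\cK$ on $L^p$. For $1<p<\infty$,
\[
\Big\|\Big(\sum_n|\cK^n*P_nf_n|^2\Big)^{1/2}\Big\|_p\lesssim(N_2+N_p)\log(2R)\Big\|\Big(\sum_n|f_n|^2\Big)^{1/2}\Big\|_p .
\]
\end{lemma}

\begin{proof}
The case $p=2$ is clear, so by duality we may assume $q=p/2>1$. We may take the sums finite and $\|\sum|f_n|^2\|_q=1$. Let $u_n=|\cK^n*P_nf_n|^2$ and $X=\|\sum u_n\|_q$. Choose $J\lesssim\log(2R)$ with $\|2^{-JA}\|\le1/(2R)$. By the Fourier support of $u_n$,
\[
u_n=Q_{n-J}u_n+\sum_{-J<l\le C}P_{n+l}u_n .
\]
The kernel $\cK^n$ is supported in $\{|2^{(n-J)A^T}x|\le1\}$. Localizing its $L^2$ bound to translates of this set gives
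\[
|Q_{n-J}u_n|\lesssim u_n*\omega^{n-J}\lesssim N_2^2\,|f_n|^2*\omega^n*\omega^{n-J}.
\]
By duality and the bound for $\mathcal M$, $\|\sum_nQ_{n-J}u_n\|_q\lesssim N_2^2$. For each $l$,
\[
\Big\|\sum_nP_{n+l}u_n\Big\|_q\lesssim\Big\|\Big(\sum_nu_n^2\Big)^{1/2}\Big\|_q\le X^{1/2}\Big(\sum_n\|u_n\|_q^q\Big)^{1/(2q)}\lesssim X^{1/2}N_p .
\]
Thus $X\lesssim N_2^2+JN_pX^{1/2}$, which proves the lemma.
\end{proof}

\section{Proof of the main theorems}

Let $\cH=L^2((0,\infty),dt/t)$, and let $\Delta_hm=m(\cdot+h)-m$.

\begin{proof}[Proof of Proposition \ref{shell}]
Let $\chi\in C_c^\infty(0,\infty)$ be such that $\chi\circ\rho=1$ on the support of the symbol of $P_0$. Put
\[
F_t(s)=\delta^{-1/2}\chi(s)\,\Phi\Big(\frac{s/t-1}\delta\Big),\qquad\mathbf F(s)=(F_t(s))_{t>0}\in\cH,\qquad\bm=\mathbf F\circ\rho .
\]
Then $F_t(s)=0$ unless $s$ and $t$ lie in a fixed compact interval $I\subset(0,\infty)$ and $|s-t|\lesssim\delta$. For $i=0,1,2$ and unit vectors $c\in\cH$, a direct computation and Schur's test give
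\begin{equation}\label{Fbounds}
\|\mathbf F^{(i)}\|_{L^\infty(\cH)}\lesssim\delta^{-i},\qquad\|\langle\mathbf F^{(i)},c\rangle\|_2\lesssim\delta^{1/2-i}.
\end{equation}
Let $1=\sum_R\eta_R$, $R=1,2,4,\dots$, be a smooth dyadic partition of unity on $\R^d$. We take $\eta_R$ supported where $|x|\le2R$ and, if $R>1$, where $|x|\ge R/2$. Let $N_p(R)$ be the norm of convolution with $\eta_R\check\bm$ from $L^p$ to $L^p(\cH)$. Dilations act isometrically on $\cH$. So by Littlewood--Paley theory and Lemma \ref{scales}, it suffices to prove
\begin{equation}\label{goal}
\sum_R\big(N_2(R)+N_p(R)\big)\log(2R)\lesssim\delta^{-\lambda(p)-1/2-\epsilon}.
\end{equation}

\emph{The critical exponent.} For a multiplier $\mathbf n$, let $\|\mathbf n\|_R$ be the norm of $f\mapsto\one_B\mathbf n(D)(\one_Bf)$ from $L^{p_d}$ to $L^{p_d}(\cH)$, where $B$ is a ball of radius $4R$. This norm is unchanged when $\mathbf n$ is translated. If $\eta$ is supported in $B(0,2R)$, it follows by Fourier inversion and localization that convolution with $\eta\check{\mathbf n}$ has norm $O(\|\widehat\eta\|_1\|\mathbf n\|_R)$. For $R>1$ we may write
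\[
\eta_R(x)=\sum_{a=1}^d\eta_{R,a}(x)(e^{ix_a/R}-1),
\]
with $\eta_{R,a}$ supported in $B(0,2R)$ and $\|\widehat{\eta_{R,a}}\|_1\lesssim1$. Hence
\begin{equation}\label{twobounds}
N_{p_d}(R)\lesssim\|\bm\|_R,\qquad N_{p_d}(R)\lesssim\sup_{|h|=1/R}\|\Delta_h\bm\|_R\quad(R>1).
\end{equation}

Write $\Omega_s=\{\rho<s\}$. Let $0<\tau\lesssim1$, and let $E_s$ be a measurable family of convex sets with $\Omega_{s-\tau}\subset E_s\subset\Omega_{s+\tau}$ for $s\in I$. Along each progression $s\in s_0+2\tau\mathbb Z$, the sets $\Omega_{s-\tau}\subset E_s$ form a chain, to which Theorem \ref{nested} applies. The same holds with $\Omega_s$ in place of $E_s$. Integrating over $s_0\in[0,2\tau]$ and using Minkowski's inequality, we get
\begin{equation}\label{continuous}
\big\|(\one_{E_s}-\one_{\Omega_s})_{s\in I}\big\|_R\lesssim R^\epsilon\tau^{1/2}.
\end{equation}
Since $\int F_t'=0$, the components of $\bm$ satisfy
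\begin{align*}
m_t&=-\int F_t'(t+u)\,(\one_{\Omega_{t+u}}-\one_{\Omega_t})\,du,\\
\Delta_hm_t&=-\int F_t'(t+u)\,(\one_{\Omega_{t+u}-h}-\one_{\Omega_{t+u}})\,du.
\end{align*}
Here $|u|\lesssim\delta$ and $|F_t'|\lesssim\delta^{-3/2}$. Let $\gamma\le1$ be a H\"older exponent of $\rho$. Apply \eqref{continuous} to the first line with $\tau\approx\delta$ and, for large $R$, to the second with $\tau\approx R^{-\gamma}$. With $L=\max(1,\delta R^\gamma)$, we obtain from \eqref{twobounds} the first of the bounds
\begin{equation}\label{Ncrit}
N_{p_d}(R)\lesssim R^\epsilon L^{-1/2},\qquad N_2(R)\lesssim L^{-1}.
\end{equation}
The second follows in the same way from $\|\bm\|_\infty\lesssim1$ and $\|\Delta_h\bm\|_\infty\lesssim\delta^{-1}|h|^\gamma$. Interpolating and summing gives \eqref{goal} for $2\le p\le p_d$.

\emph{Other exponents.} Now let the pair be compatible. By Lemma \ref{reg} we may take $\gamma=1$, and $\|\Delta_h\nabla\rho\|_2\lesssim|h|^{1/2}$ on compact sets away from $0$. Let $F$ be scalar or $\cH$-valued and supported in $I$. Since $|\Omega_s|=s^{\tr A}|\Omega|$, we have $\|F\circ\rho\|_2\lesssim\|F\|_2$. By Plancherel's theorem and the chain rule, for large $R$,
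\[
\|\eta_R(F\circ\rho)^\vee\|_2\lesssim R^{-1}\sup_{|h|=1/R}\|\Delta_h(F'(\rho)\nabla\rho)\|_2\lesssim R^{-2}\|F''\|_2+R^{-3/2}\|F'\|_\infty .
\]
By Cauchy--Schwarz,
\[
N_1(R)\lesssim R^{d/2}\|\eta_R\check\bm\|_{L^2(\cH)},\qquad N_\infty(R)\lesssim R^{d/2}\sup_{|c|=1}\|\eta_R\langle\check\bm,c\rangle\|_2 .
\]
Taking $F=\mathbf F$ and $F=\langle\mathbf F,c\rangle$, and using \eqref{Fbounds}, we find
\[
N_1(R)\lesssim\delta^{-d/2}L^{(d-3)/2},\qquad N_\infty(R)\lesssim\delta^{-(d-1)/2}L^{(d-3)/2}.
\]
Interpolation with \eqref{Ncrit} gives $N_p(R)\lesssim R^\epsilon\delta^{-\lambda(p)-1/2}L^{-b}$, where for $0<\theta<1$
\[
b=\frac{1-(d-2)\theta}2\ \text{ if }\ \frac1p=\frac{1-\theta}{p_d},\qquad b=1-\frac{(d-1)\theta}2\ \text{ if }\ \frac1p=\frac{1+\theta}2 .
\]
We have $b>0$ whenever $d\le3$. For $d\ge4$, we have $b>0$ exactly in the range \eqref{prange}. This proves \eqref{goal}.
\end{proof}

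\begin{proof}[Proof of Theorems \ref{main} and \ref{range}]
By dyadic decompositions at $s=1$ and at $s=0$,
\[
s(1-s)_+^\lambda=C\sum_{j\ge1}2^{-j\lambda}\Phi_j(2^j(s-1))+C\sum_{j\ge1}2^{-j}\widetilde\Phi_j(2(2^js-1)),\qquad s>0,
\]
with $\Phi_j$ and $\widetilde\Phi_j$ as in Proposition \ref{shell}. Since $dt/t$ is dilation invariant,
\[
\|G^\lambda f\|_p\lesssim\sum_{j\ge1}\big(2^{-j(\lambda-\lambda(p)-\epsilon)}+2^{-j}\big)\|f\|_p .
\]
The series converges when $\epsilon<\lambda-\lambda(p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Mellin transform $\int_0^1s^{-i\sigma}(1-s)^\lambda\,ds$ is a beta integral, with modulus comparable to $(1+|\sigma|)^{-\lambda-1}$. So if $m\circ\exp\in L^2_{\lambda+1}(\R)$, then $m(s)=\int c(t)\frac st(1-\frac st)_+^\lambda\frac{dt}t$ with $\|c\|_\cH\lesssim\|m\circ\exp\|_{L^2_{\lambda+1}}$. Hence
\begin{equation}\label{pointwise}
\sup_{t>0}|m(\rho(D)/t)f|\lesssim\|m\circ\exp\|_{L^2_{\lambda+1}}\,G^\lambda f .
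\end{equation}
For (i), we may assume $p\ge2$. Applying \eqref{pointwise} to $\chi\,m(2^n\cdot)$ bounds $|m(\rho(D))P_nf|$ by $C\sup_t\|\phi\,m(t\cdot)\|_{L^2_\alpha}\,G^{\alpha-1}(P_nf)$. By Khintchine's inequality, Theorem \ref{main} extends to $\ell^2$-valued functions. Littlewood--Paley theory now gives (i).

For (ii), choose $-1/2<\lambda<\nu-1/2$, and take $\beta$ supported in $\Omega_{1/4}$. We can write
\[
(1-\rho)_+^\nu=m_1\circ\rho+\beta+(1-\beta)\,m_2\circ\rho ,
\]
where $m_1\circ\exp\in L^2_{\lambda+1}$ and $m_2\in C_c^\infty(0,\infty)$. By \eqref{pointwise}, the maximal function is $O(G^\lambda f+\mathcal Mf+\mathcal MG^\lambda f)$.
\end{proof}

\begin{remark}\label{obstruction}
Let $d\ge4$, $A=\operatorname{diag}(1,\dots,1,2)$ and $\Omega=\{|\xi'|<1,\ |\xi_d|<1\}$. This pair is compatible, and $\rho^2=|\xi'|^2+(\xi_d-|\xi'|^2)_+$ for $\xi_d>0$. Suppose that some $G^\lambda$ is bounded on $L^p$. By \eqref{pointwise}, a smooth localization of $(\xi_d-|\xi'|^2)_+$ near a point with $\xi_d=|\xi'|=1$ is then an $L^p$ multiplier. Its kernel must lie in $L^p\cap L^{p'}$. By stationary phase, this kernel has size $|x|^{-(d+3)/2}$ for large $x$ in an open cone. Hence $|1/p-1/2|<3/(2d)$.
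\end{remark}

\begin{thebibliography}{99}
\bibitem{Al} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003), 1--35.
\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.
\bibitem{Bl} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993), 151--157.
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.
\bibitem{Ca} A. Carbery, \emph{The boundedness of the maximal Bochner--Riesz operator on $L^4(\R^2)$}, Duke Math. J. 50 (1983), 409--416.
\bibitem{CGT} A. Carbery, G. Gasper and W. Trebels, \emph{Radial Fourier multipliers of $L^p(\R^2)$}, Proc. Nat. Acad. Sci. U.S.A. 81 (1984), 3254--3255.
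\bibitem{Ch} M. Christ, \emph{On almost everywhere convergence of Bochner--Riesz means in higher dimensions}, Proc. Amer. Math. Soc. 95 (1985), 16--20.
\bibitem{Cl} L. Cladek, \emph{On the square function associated with generalized Bochner--Riesz means}, arXiv:1510.05199.
\bibitem{Gu} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.
\bibitem{LRS1} S. Lee, K. M. Rogers and A. Seeger, \emph{Improved bounds for Stein's square functions}, arXiv:1012.2159.
\bibitem{LRS2} S. Lee, K. M. Rogers and A. Seeger, \emph{Square functions and maximal operators associated with radial Fourier multipliers}, arXiv:1207.6582.
\bibitem{O1} OpenAI, \emph{Critical local smoothing for the three-dimensional wave equation}, preprint, September 24, 2026, github.com/openai/math.
\bibitem{O2} OpenAI, manuscript on local smoothing for the Euclidean wave equation, October 25, 2026; summarized in Section 3 of \cite{Te}.
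\bibitem{Ri} N. M. Rivi\`ere, \emph{Singular integrals and multiplier operators}, Ark. Mat. 9 (1971), 243--278.
\bibitem{RdF} J. L. Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoamericana 1 (1985), 1--14.
\bibitem{Se1} A. Seeger, \emph{On quasiradial Fourier multipliers and their maximal functions}, J. Reine Angew. Math. 370 (1986), 61--73.
\bibitem{Se2} A. Seeger, \emph{Some inequalities for singular convolution operators in $L^p$-spaces}, Trans. Amer. Math. Soc. 308 (1988), 259--272.
\bibitem{SZ} A. Seeger and S. Ziesler, \emph{Riesz means associated with convex domains in the plane}, Math. Z. 236 (2001), 643--676.
\bibitem{St} E. M. Stein, \emph{Localization and summability of multiple Fourier series}, Acta Math. 100 (1958), 93--147.
\bibitem{SW} E. M. Stein and S. Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. 84 (1978), 1239--1295.
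\bibitem{Te} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.
\end{thebibliography}
\end{document}
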